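\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\bt}{\mathbf t}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\bE}{\boldsymbol{\mathcal E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\noindent{\LARGE\bf Global analytic structure of quasiclassical conformal blocks}
\vspace{0.6cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Quasiclassical conformal blocks generate the accessory parameters of Fuchsian equations whose monodromy has prescribed traces along a pants decomposition. They are usually known only as series near a degeneration. We describe their analytic continuation for any number of singular points, any channel and arbitrary complex exponents. The accessory parameters continue to the whole Teichm\"uller space, and to all values of the exponents, with no singularities other than algebraic branch points. For non-resonant internal exponents, every solution of the monodromy problem is a continuation of one of the perturbative series. Both statements hold in any genus. The proof rests on a conservation law for WKB periods which comes from a Steinberg symbol.
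\end{abstract}

\section{Introduction}

A second order Fuchsian equation with $n\ge4$ singular points $t_0=0$, $t_1=1$, $t_2,\dots,t_{n-2}$, $t_{n-1}=\infty$ can be brought to the form $\psi''+T\psi=0$, where
\begin{equation}\label{ode}
T=\sum_{k=0}^{n-2}\frac{\delta_k}{(z-t_k)^2}+\frac{\delta_{n-1}-\sum_{k=0}^{n-2}\delta_k}{z(z-1)}+\sum_{k=2}^{n-2}\frac{(t_k-1)\,\mathcal E_k}{z(z-1)(z-t_k)}
\end{equation}
and $\delta_k=\frac14-\theta_k^2$. The local exponents $\frac12\pm\theta_k$ leave the $d=n-3$ accessory parameters $\mathcal E_k$ undetermined. The case $n=4$ is Heun's equation. One way to fix these parameters is to cut the punctured sphere into pairs of pants along curves $\gamma_1,\dots,\gamma_d$, and to prescribe the traces of the corresponding monodromy matrices:
\begin{equation}\label{mon}
\Tr M_j=-2\cos2\pi\sigma_j,\qquad j=1,\dots,d.
\end{equation}
According to Zamolodchikov \cite{Zam}, see also \cite{Tes,LLNZ}, this problem is solved by
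\begin{equation}\label{grad}
\mathcal E_k=t_k\,\frac{\partial\mathcal W}{\partial t_k},
\end{equation}
where $\mathcal W$ is the large central charge limit of the logarithm of a Virasoro conformal block, suitably rescaled. The same function is the Nekrasov--Shatashvili free energy of a gauge theory \cite{NRS}, and it enters the Trieste formula for Heun connection coefficients \cite{BILT}. Exponentiation of the Virasoro series is studied in \cite{BDK,GH}.

All these descriptions give $\mathcal W$ as a series near the point where the curves $\gamma_j$ are pinched. In their work on the Trieste formula, Lisovyy and Naidiuk \cite{LN} observe that there is not even a conjecture for its global behavior. They also suggest using \eqref{mon}--\eqref{grad} as the definition of $\mathcal W$, and we adopt this definition.

Several pieces of the picture are known, mostly for a single accessory parameter. Convergence near the degeneration is treated in \cite{Men}. Integer shifts of $\sigma$ give further solutions of \eqref{mon} \cite{FK}, and these were found to join into an infinitely sheeted Riemann surface in the heavy-light regime \cite{FW}. The poles of the series at $2\sigma\in\Zb$ have been resummed into branch cuts \cite{Bec,GMS,BGPT}. For $d=1$ one can also appeal to the perturbation theory of Hill's equation \cite{MS}. For $d>1$, \eqref{mon} is a system of transcendental equations. Its solutions could a priori be non-isolated, escape to infinity, or meet natural boundaries, and some of them could be unrelated to any series.

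We show that none of this happens. Let $\mathcal T$ be the Teichm\"uller space, i.e.\ the universal cover of the space of positions $\bt$. Let $\mathcal P$ and $\mathcal B$ be two copies of $\mathcal T\times\Cb^n\times\Cb^d$, and define a holomorphic map
\[
\Pi:\mathcal P\to\mathcal B,\qquad(\bt,\bth,\bE)\mapsto(\bt,\bth,\Tr M_1,\dots,\Tr M_d).
\]
Solving \eqref{mon} means inverting $\Pi$.

\begin{thm}\label{A}
For any $n$ and any pants decomposition, every point of $\mathcal B$ has a connected neighborhood $B$ such that $\Pi$ maps each connected component of $\Pi^{-1}(B)$ onto $B$ as a finite branched covering. There are infinitely many such components. In particular:
\begin{itemize}
\item[(i)] For all $\bt\in\mathcal T$, $\bth\in\Cb^n$, $\bs\in\Cb^d$, the solutions of \eqref{mon} form an infinite discrete set.
\item[(ii)] Let $\ell:[0,1]\to\mathcal B$ be a path and $\bE(s)$, $0\le s<1$, a continuous solution along it. Then $\bE(s)$ has a finite limit as $s\to1$. Near the endpoint, each $\mathcal E_k$ is a root of a monic polynomial whose coefficients are holomorphic at $\ell(1)$.
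\end{itemize}
\end{thm}

For $2\sigma_j\notin\Zb$ we write $\mathcal W_{\bs}$ for the perturbative series with internal exponents $\bs$; it is constructed in Section~\ref{secpert}.

\begin{thm}\label{B}
Fix $\bth$ and $\bs$ with $2\sigma_j\notin\Zb$ for all $j$, and let $\mathcal Y\subset\mathcal T\times\Cb^d$ be the set of solutions of \eqref{mon}. Every irreducible component of $\mathcal Y$ projects onto $\mathcal T$ and contains the solution \eqref{grad} defined by $\mathcal W_{\bs+\mathbf m}$ for some $\mathbf m\in\Zb^d$. Thus every equation \eqref{ode} satisfying \eqref{mon} is reached from one of these series by analytic continuation in $\bt$, possibly ending at a branch point.
\end{thm}

Hence, away from collisions of the $t_k$, the only singularities of $\mathcal W$ on any sheet are algebraic branch points, at which $\mathcal W$ and its gradient stay finite. Such points do occur (Subsection~\ref{secheun}). Theorem~\ref{A} has no genericity assumptions. It covers vacuum blocks, and it shows that the accessory parameters have no poles at $2\sigma_j\in\Zb$. Theorem~\ref{C} below extends both results to arbitrary genus.

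The closest results come from the theory of projective structures on closed surfaces. Dumas \cite{Dum} proved that, on a fixed Riemann surface bounding a 3-manifold, the structures whose holonomy extends to the manifold form a discrete set. Baba \cite{Baba} proved a local branched covering theorem with path lifting for pairs of structures with equal holonomy. We borrow from \cite{Dum} the idea of playing an isotropy property of limits against the positivity of a period pairing on strata of quadratic differentials. Isotropy constrains only the real parts of WKB periods, and to prevent escape to infinity we need a conservation law for their imaginary parts. We derive it from the $K_2$-class of Fock and Goncharov \cite{FG}, in a way reminiscent of the use of tame symbols in \cite{CCGLS}.

Section~\ref{secpert} treats the monodromy problem near the degeneration. Section~\ref{secsym} proves an algebraic identity for representations with bounded traces along the $\gamma_j$, and Section~\ref{secwkb} converts it into the conservation law. The theorems are proved in Section~\ref{secapp}, and the last section lists open questions.

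\section{Perturbative solutions of the monodromy problem}\label{secpert}

\subsection{Plumbing coordinates}
The curves $\gamma_j$ correspond to the inner edges of a trivalent tree whose outer edges are labeled by the punctures. Attach to every vertex a sphere with three marked points, one for each adjacent edge. At each marked point choose a M\"obius coordinate $x$ which vanishes there and equals $1,\infty$ at the other two. Gluing along the inner edges by $xx'=\tau_j$, with $0<|\tau_j|<\epsilon$ and $\epsilon$ small, produces an $n$-punctured sphere. The universal cover of this punctured polydisc is an open set $\mathcal T_\epsilon\subset\mathcal T$, on which $\gamma_j$ is the circle $|x|=|\tau_j|^{1/2}$. All coordinate changes are M\"obius, so $T\,dz^2$ transforms as a quadratic differential.

Consider the annulus $x=\tau_j^{1/2}e^{i\vartheta}$, $|\im\vartheta|<2$. The punctures on one side of it have $x=O(\tau_j)$, and those on the other side have $|x|>\frac12$. Therefore, up to $O(|\tau_j|^{1/2})\,dx/x$, the form $\varpi_{kl}=d\ln\frac{z-t_k}{z-t_l}$ equals $\pm dx/x$ there if $\gamma_j$ separates $t_k$ from $t_l$, and $0$ otherwise. For each edge $e$ of the tree, choose two paths between punctures, $k\to l$ and $k'\to l'$, which share only the edge $e$ and traverse it in the same direction. Put $\phi_e=\varpi_{kl}\varpi_{k'l'}$. On the $j$-th annulus,
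\begin{equation}\label{phi}
\phi_e=\bigl(\delta_{ej}+O(|\tau_j|^{1/2})\bigr)\,dx^2/x^2,
\end{equation}
where $\delta_{ej}$ is the Kronecker symbol. For an outer edge, $\phi_e$ has one double pole, with coefficient $1$, at the corresponding puncture. For inner edges, the $\phi_j$ have only simple poles, and by \eqref{phi} they form a basis of such differentials. We can thus write
\[
T\,dz^2=\sum_{k\ \mathrm{outer}}\delta_k\phi_k+\sum_{j\ \mathrm{inner}}\bigl(\tfrac14-\omega_j^2\bigr)\phi_j,
\]
and use the $\omega_j^2$ in place of the $\mathcal E_k$. On the $j$-th annulus, $\chi=x^{-1/2}\psi$ satisfies Hill's equation
\begin{equation}\label{hill}
\chi_{\vartheta\vartheta}+\bigl(\omega_j^2+r_j(\vartheta)\bigr)\chi=0,\qquad|r_j|\le C|\tau_j|^{1/2}(1+N^2),
\end{equation}
where $N=\max_j|\omega_j|$ and $C$ depends only on $\bth$. Condition \eqref{mon} says that its Floquet multipliers are $e^{\pm2\pi i\sigma_j}$.

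The traces $\Tr M_j$ are single-valued holomorphic functions of $(\boldsymbol\tau,\boldsymbol\omega^2)$. By \eqref{hill} they are locally bounded, so they extend holomorphically to the full polydisc, and they equal $-2\cos2\pi\omega_j$ at $\boldsymbol\tau=0$. If $2\sigma_j\notin\Zb$, the implicit function theorem gives for each $\mathbf m\in\Zb^d$ a locally unique holomorphic solution
\begin{equation}\label{branch}
\omega_j^2=(\sigma_j+m_j)^2+O(\boldsymbol\tau).
\end{equation}
The form $\sum_k\mathcal E_k\,d\ln t_k$ is closed on it, because traces along disjoint curves Poisson commute \cite{Iwa,Tes,NRS}. Its primitive is, by definition, $\mathcal W_{\bs+\mathbf m}$. Closedness serves only to pass from $\bE$ to $\mathcal W$ and is not used in the proofs.

\subsection{A bound near the degeneration}
\begin{lemma}\label{barrier}
Fix $\bth,\bs$. For sufficiently small $\epsilon$, the function $N$ is bounded on every path-connected set of solutions of \eqref{mon} lying over $\mathcal T_\epsilon$.
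\end{lemma}
\begin{proof}
Suppose that $N\ge2$ and $|\omega_j|\ge N/2$, so that $r_j/\omega_j^2=O(\epsilon^{1/2})$. Put
\[
\Omega=\frac1{2\pi}\int_0^{2\pi}\sqrt{\omega_j^2+r_j}\,d\vartheta,\qquad s=\frac1\Omega\int_0^\vartheta\sqrt{\omega_j^2+r_j}\,d\vartheta.
\]
The map $\vartheta\mapsto s$ commutes with translation by $2\pi$ and is $O(\epsilon^{1/2})$-close to the identity in the strip. By Cauchy's estimates, $\tilde\chi=(ds/d\vartheta)^{1/2}\chi$ satisfies $\tilde\chi_{ss}+(\Omega^2+\tilde r)\tilde\chi=0$ with $\tilde r=O(\epsilon^{1/2})$ for real $s$. This equation has a nonzero solution $e^{i\sigma_js}\sum_lc_le^{ils}$. Parseval's identity gives $|\Omega^2-(\sigma_j+l)^2|\le\sup|\tilde r|$ for some $l\in\Zb$. For small $\epsilon$ we conclude that
\[
|\Omega/\omega_j-1|\le\tfrac1{10},\qquad\operatorname{dist}(\Omega,\pm\sigma_j+\Zb)\le\tfrac1{10}.
\]
The second inequality confines $\Omega$ to a set whose components have diameter less than $1$.

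Now take a path of solutions starting with $N\le N_1$, where $N_1\ge2$, and suppose that $N$ reaches $2N_1$. At the first such moment, $|\omega_j|=2N_1$ for some $j$. Go back to the last moment when $|\omega_j|=N_1$. The estimates above hold in between, so $\Omega$ changes by less than $1$. But $|\Omega|$ grows from at most $1.1N_1$ to at least $1.8N_1$, a contradiction.
\end{proof}

\section{Steinberg symbols and pants decompositions}\label{secsym}

\subsection{A symbol on sequences}
Fix a sequence $\lambda_m\to+\infty$ and a non-principal ultrafilter on $\mathbb N$. In this section and the next, limits are taken along the ultrafilter, and sequences which agree for almost all $m$ are identified. The index $m$ is often omitted. For a complex sequence $x$, put
\[
\nu(x)=\lim\lambda_m^{-1}\ln|x_m|\in[-\infty,+\infty].
\]
Let $G$ be the multiplicative group of sequences of nonzero numbers. Choose a $\Qb$-subspace $\Lambda\subset\Rb$ containing $\pi$, and a $\Qb$-linear map $\varphi:\Rb\to\Qb$. We define two homomorphisms on $G$.
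\begin{itemize}
\item $\alpha:G\to\Rb/\Lambda$ is the argument of $\lim x_m/|x_m|$.
\item $\mu:G\to\Qb$ is any extension of $\varphi\circ\nu$ from the subgroup where $\nu$ is finite. An extension exists because $\Qb$ is divisible.
\end{itemize}
The symbol
\[
\{x,y\}=\mu(x)\alpha(y)-\mu(y)\alpha(x)\in\Rb/\Lambda
\]
is bimultiplicative and skew-symmetric. Call $x$ \emph{negligible} if it has a limit in $\Cb^*$ with argument in $\Lambda$. Then $\mu(x)=0$ and $\alpha(x)=0$. In particular, signs can be ignored.

For three sequences of pairwise non-proportional vectors in $\Cb^2$, set $\Delta_{ij}=\det(\xi_i,\xi_j)$ and
\[
c(\xi_0,\xi_1,\xi_2)=\{\Delta_{01},\Delta_{12}\}+\{\Delta_{12},\Delta_{20}\}+\{\Delta_{20},\Delta_{01}\}.
\]
This expression is alternating and invariant under sequences in $\mathrm{SL}_2(\Cb)$.

\begin{lemma}\label{cocycle}
We have $\{x,1-x\}=0$, and $c$ is a cocycle.
\end{lemma}
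\begin{proof}
If $\lim x\notin\{0,1,\infty\}$, then $\mu(x)=\mu(1-x)=0$. If the limit is $0$, $1$ or $\infty$, then respectively $1-x$, $x$ or $(1-x)/x$ is negligible. The symbol vanishes in all cases.

For four vectors put $X=\Delta_{01}\Delta_{23}$, $Y=\Delta_{02}\Delta_{13}$, $W=\Delta_{03}\Delta_{12}$. Expanding by bimultiplicativity, the coboundary of $c$ equals
\[
\{X,Y\}+\{Y,W\}+\{W,X\}=-\{X/Y,W/Y\}.
\]
This is zero by the Pl\"ucker relation $X+W=Y$.
\end{proof}

\subsection{A vanishing result}
Let $S$ be the sphere with small discs around the punctures removed, and $\Gamma=\pi_1(S)$. Let $\mathsf T$ be a triangulation of $S$, with loops allowed, which has exactly one vertex on each boundary circle.

\begin{prop}\label{vanish}
Let $\rho_m:\Gamma\to\mathrm{SL}_2(\Cb)$ be representations whose eigenvalues along the boundary circles and the curves $\gamma_j$ are negligible. Assign vectors $\rho_m$-equivariantly to the vertices of the lift of $\mathsf T$ to the universal cover $\tilde S$, so that the determinants along all edges are nonzero. Then the sum of $c$ over the positively oriented triangles of $\mathsf T$ is zero.
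\end{prop}
\begin{proof}
Call \emph{lines} the components of the preimages in $\tilde S$ of the boundary circles and of the $\gamma_j$. Let $\mathcal V$ be the $\Gamma$-set of all lifted vertices and all lines. The stabilizer of a line is infinite cyclic, and generators belonging to different lines do not commute. Assign to each line an eigenvector of its stabilizer. This can be done equivariantly up to powers of the eigenvalues, which do not affect $c$.

We may assume that distinct elements of $\mathcal V$ carry non-proportional vectors. Indeed, the representation variety of $\Gamma$ is irreducible, and in a Schottky representation non-commuting elements have no common eigenvector. So the requirement is met outside countably many proper subvarieties in the space of representations and vertex vectors. For each $m$ we make a perturbation so small that the edge determinants and the eigenvalues change by factors tending to $1$.

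Let $|\mathcal V|$ be the simplicial complex whose simplices are all finite subsets of $\mathcal V$. Since $\Gamma$ is torsion-free and no nontrivial element fixes two points of $\mathcal V$, it acts freely on simplices of positive dimension. By Lemma~\ref{cocycle}, $c$ is a cellular 2-cocycle on $|\mathcal V|/\Gamma$. We compare two equivariant maps $\tilde S\to|\mathcal V|$, both sending each boundary line to its own vertex in $|\mathcal V|$.

The first is given by $\mathsf T$, together with a collar at each boundary circle which is mapped onto the cone over the boundary edge. The additional triangle carries vectors $(\eta,\xi,M\xi)$, where $\eta$ is an eigenvector of $M$. Two of its three determinants agree up to a negligible factor, so $c$ vanishes on it. The integral of $c$ is therefore the sum in the statement.

The second map collapses every line to its vertex. Each pair of pants is cut by three seams into two hexagons, and these are mapped onto triangles. The two triangles have the same sides modulo $\Gamma$, in opposite cyclic order. Their contributions cancel, and the integral of $c$ is zero.

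Linear interpolation is an equivariant homotopy between the two maps, constant on the boundary lines. They thus induce homotopic maps from the closed surface, obtained by collapsing each boundary circle, to $|\mathcal V|/\Gamma$. The two integrals coincide.
\end{proof}

For functions $a,b$ on the unoriented edges of a triangulation, we write
\[
\langle a,b\rangle=\sum_{\text{triangles}}\ \sum_{i\in\Zb/3}\bigl(a_{e_i}b_{e_{i+1}}-a_{e_{i+1}}b_{e_i}\bigr),
\]
where $e_1,e_2,e_3$ are the sides in counterclockwise order. The sum of $c$ over the triangles is then $\langle\mu(\Delta),\alpha(\Delta)\rangle$, with $\Delta_e$ the determinant along $e$.

\section{Large accessory parameters}\label{secwkb}

\subsection{The conservation law}
Introduce a scale $\lambda>0$ and put
\[
\bE=\lambda^2\mathbf E,\qquad q=-\sum_{k=2}^{n-2}\frac{(t_k-1)E_k}{z(z-1)(z-t_k)}.
\]
Then $T=T_0-\lambda^2q$, where $T_0$ depends only on $\bt,\bth$. Fix a point $b_*\in\mathcal B$ lying over $\bt_*$, and a vector $\mathbf E_*\ne0$. Let $q_*$ be the corresponding function, and let $Z$ be the set of all punctures and zeros of $q_*\,dz^2$. Since the poles are at most simple, $|q_*||dz|^2$ is a flat metric on the closed sphere. Its cone points lie in $Z$ and have angles in $\pi\Zb_{>0}$.

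Call a geodesic segment \emph{level} if $\re(\sqrt{q_*}\,dz)$ vanishes along it. Choose a triangulation $\mathsf T_*$ by Euclidean triangles such that $Z$ consists of vertices, no edge joins two points of $Z$, and no edge is level. It can be obtained by subdividing any geodesic triangulation containing $Z$ among its vertices, and moving the other vertices slightly. Edges with an endpoint in $Z$ are called \emph{spokes}, and the remaining ones \emph{regular}. On each edge $e$, the sign of the integral is fixed by
\[
u_e=\re\int_e\sqrt{q_*}\,dz>0.
\]

Let $o\in Z$, and let $v_1,\dots,v_r$ be its neighbors in counterclockwise order. We write $v_{r+1}$ for $v_1$ reached after one turn. A triangle $ov_iv_{i+1}$ is \emph{crossing} if it contains a level segment issuing from $o$. In that case
\begin{equation}\label{cross}
u_{v_iv_{i+1}}=u_{ov_i}+u_{ov_{i+1}},
\end{equation}
and otherwise $u_{v_iv_{i+1}}=|u_{ov_i}-u_{ov_{i+1}}|$. There is at least one crossing triangle, and we number the neighbors so that $ov_rv_{r+1}$ is crossing. The crossing triangles divide the spokes at $o$ into groups, called \emph{sectors}. For the indicator function $\mathbf 1_\Sigma$ of a sector $\Sigma=\{ov_j,\dots,ov_l\}$, we have
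\begin{equation}\label{tele}
\langle u,\mathbf 1_\Sigma\rangle=0.
\end{equation}
Indeed, the triangles inside the sector contribute $u_{ov_{i+1}}-u_{ov_i}$, and by \eqref{cross} the two ends contribute $u_{ov_j}$ and $-u_{ov_l}$.

For $(\bt,\mathbf E)$ near $(\bt_*,\mathbf E_*)$ and a regular edge $e$, put $J_e=\int_e\sqrt q\,dz$. For a spoke $ov_i$ in the sector $\Sigma$, put $J_{ov_i}=\int_{v_j}^{v_i}\sqrt q\,dz$, integrating along the regular edges $v_jv_{j+1},\dots,v_{i-1}v_i$. Here we use the branch for which $\re\int_o^{v_i}\sqrt{q_*}\,dz>0$. All these paths are fixed and avoid $Z$. Hence
\[
\mathcal H=\langle u,\im J\rangle
\]
is a continuous function of $(\bt,\mathbf E)$ near $(\bt_*,\mathbf E_*)$, even where multiple zeros of $q_*$ split.

\begin{prop}\label{cons}
There are $\epsilon,C>0$ with the following property. For every $\lambda>1/\epsilon$, the oscillation of $\mathcal H$ is at most $C/\lambda$ along any path in $\mathcal P$ on which $|\Pi-b_*|<\epsilon$ and $|\mathbf E-\mathbf E_*|<\epsilon$.
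\end{prop}

The bound does not depend on the length of the path, and this will be essential.

\subsection{WKB estimates}
Consider a sequence of equations with
\begin{equation}\label{seq}
\lambda_m\to\infty,\qquad\Pi\to b_*,\qquad\mathbf E\to\mathbf E_*.
\end{equation}
By a solution we now mean a sequence of solutions on the universal cover, and $\Delta$ denotes the Wronskian. Put $L_z(\psi)=\nu(|\psi(z)|+|\psi'(z)|)$. Then
\begin{equation}\label{ultra}
L_z(\psi+\chi)\le\max\bigl(L_z(\psi),L_z(\chi)\bigr),\qquad\nu\bigl(\Delta(\psi,\chi)\bigr)\le L_z(\psi)+L_z(\chi).
\end{equation}
For $z$ not above $Z$, let $\xi_z$ be the solution with $\xi_z(z)=0$ and $\xi_z'(z)=(\lambda^2q(z))^{1/4}$. The root is chosen in the same way at all lifts of a point. We write $x\approx y$ if $x/y$ tends to a fourth root of unity.

\begin{lemma}\label{wkb}
(a) Let $zz'$ be a non-level geodesic segment avoiding $Z$, with the branch chosen so that $\re\int_z^{z'}\sqrt{q_*}\,dz>0$. Then
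\[
\Delta(\xi_z,\xi_{z'})\approx\tfrac12\exp\Bigl(\lambda\int_z^{z'}\sqrt q\,dz\Bigr),\qquad L_z(\xi_{z'})=\re\int_z^{z'}\sqrt{q_*}\,dz.
\]
(b) Fix a component of the preimage of a small punctured disc around $o\in Z$. As $z\to o$ in it with bounded argument, $L_z(\psi)$ has a limit $L_o(\psi)$. This limit satisfies \eqref{ultra} and is invariant under the monodromy around $o$.
\end{lemma}
\begin{proof}
(a) In terms of $w=\lambda\int_z\sqrt q\,dz$ and $\chi=(\lambda^2q)^{1/4}\psi$, the equation reads $\chi_{ww}=(1+O(\lambda^{-2}))\chi$. The segment has $w$-length $O(\lambda)$, and $\re w$ increases along it for large $m$. By the Liouville--Green estimate \cite[Ch.~6]{Olv}, the solution with $\chi(0)=0$, $\chi_w(0)=1$ has $\chi$ and $\chi_w$ both equal to $\frac12e^w(1+o(1))$ at the endpoint. Exchanging the roles of $z$ and $z'$, we obtain both statements.

(b) Put $\zeta=z-o$. If $o=\infty$, put $\zeta=1/z$ and replace $\psi$ by $\zeta\psi$, which does not change $L_z$. On any fixed small annulus around $o$ we have $|T|\le C\lambda^2/|\zeta|$ for large $m$, with $C$ independent of the annulus. Gronwall's inequality for $\lambda|\zeta|^{-1/2}|\psi|+|\psi'|$ then gives
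\[
|L_z(\psi)-L_{z'}(\psi)|\le C'\int_z^{z'}|\zeta|^{-1/2}|d\zeta|.
\]
For a path made of a radial segment and an arc of bounded angle, the integral tends to $0$ as $z,z'\to o$. This proves all the claims.
\end{proof}

The next lemma replaces a local analysis of turning points and poles.

\begin{lemma}\label{center}
For each $o\in Z$ there is a solution $\xi_o$ with $L_o(\xi_o)\le0$ such that $s_i=\Delta(\xi_o,\xi_{v_i})$ satisfies $\nu(s_i)=u_{ov_i}$ for $1\le i\le r+1$. If $ov_iv_{i+1}$ is not crossing, then
\[
s_{i+1}/s_i\approx\exp\lambda\bigl(J_{ov_{i+1}}-J_{ov_i}\bigr).
\]
\end{lemma}
\begin{proof}
Put $\eta_i=\exp(-\lambda u_{ov_i})\,\xi_{v_i}$. Letting $z\to o$ along a spoke in Lemma~\ref{wkb}(a) gives $L_o(\eta_i)=0$. By \eqref{cross}, $\nu(\Delta(\eta_r,\eta_{r+1}))=0$. Expand $\eta_i$ in the basis $\eta_r,\eta_{r+1}$. By \eqref{ultra}, the larger of $\nu(\Delta(\eta_r,\eta_i))$ and $\nu(\Delta(\eta_{r+1},\eta_i))$ is exactly $0$. Hence $\nu(\Delta(\eta_r+\kappa\eta_{r+1},\eta_i))=0$ for all constants $\kappa\in\Cb$ but at most one. Take $\xi_o=\eta_r+\kappa\eta_{r+1}$ with $\kappa$ avoiding the finitely many exceptions.

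For a non-crossing triangle, write $v,v'$ for $v_i,v_{i+1}$ and $h,h'$ for $u_{ov},u_{ov'}$. Take a point $z$ on $ov$ close to $o$, and use the Pl\"ucker relation
\[
s_i\,\Delta(\xi_z,\xi_{v'})-s_{i+1}\,\Delta(\xi_z,\xi_v)=\Delta(\xi_o,\xi_z)\,\Delta(\xi_v,\xi_{v'}).
\]
For each term on the left, $\nu$ tends to $h+h'$ as $z\to o$. For the right side, $\nu\le L_z(\xi_o)+|h-h'|$, which is strictly smaller once $z$ is close enough to $o$. Therefore $s_{i+1}/s_i\approx\Delta(\xi_z,\xi_{v'})/\Delta(\xi_z,\xi_v)$. Lemma~\ref{wkb}(a) and Cauchy's theorem for the triangle $zvv'$ finish the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{cons}}
Let $\Lambda$ be the $\Qb$-span of $\pi$ and of the arguments of the monodromy eigenvalues prescribed by $b_*$, at the punctures and along the $\gamma_j$. This is a countable set depending only on $b_*$. Take a sequence \eqref{seq} and a $\Qb$-linear map $\varphi:\Rb\to\Qb$. Assign the solutions $\xi_v$ and $\xi_o$ to the vertices, and extend the assignment equivariantly. Let $\Delta_e$ be the resulting Wronskians on the edges of $\mathsf T_*$, with $\Delta_{ov_i}=s_i$ for $1\le i\le r$. We claim that
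\begin{equation}\label{zero}
\langle\mu(\Delta),\alpha(\Delta)\rangle=0.
\end{equation}

To apply Proposition~\ref{vanish}, we replace each puncture $o$ by a boundary circle with one vertex. The spoke $ov_1$ is doubled into two edges, with Wronskians $s_1$ and $s_{r+1}$. Together with the boundary loop they bound a new triangle. The loop has Wronskian $l=\Delta(\xi_o,M\xi_o)$, where $M$ is the local monodromy acting by $\xi_{v_{r+1}}=M\xi_{v_1}$. If $l$ vanishes, we perturb the representation and $\xi_o$ to make it nonzero. The perturbation can be so small that $\nu(l)=-\infty$ and the nonzero Wronskians change by factors tending to $1$.

Put $\varrho=s_{r+1}/s_1$ and $f=\Delta(\xi_{v_r},\xi_{v_{r+1}})$. The modification adds $\{f/s_r,\varrho\}$ to the contribution of $ov_rv_{r+1}$, and the new triangle contributes $\{l/s_1,\varrho\}$. Since $\nu(\varrho)=0$, and $\nu(f/s_rs_1)=0$ by \eqref{cross}, the total change is $\mu(l)\alpha(\varrho)$.

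By Lemma~\ref{wkb}(b), $\nu(l)\le0$. If $\nu(l)=0$, then $\mu(l)=0$. If $\nu(l)<0$, write the unperturbed $M$ in the basis $\xi_o,\eta_1$, whose Wronskian has $\nu=0$. One diagonal entry is $\varrho$. The off-diagonal entries are, up to sign, $\Delta(\xi_o,M\xi_o)$ and $\Delta(\eta_1,M\eta_1)$ divided by $\Delta(\xi_o,\eta_1)$, so their product tends to $0$. Hence $\varrho^2-\varrho\Tr M+1\to0$. Thus $\varrho$ tends to a limiting eigenvalue, and $\alpha(\varrho)=0$. In both cases the change vanishes, and \eqref{zero} follows from Proposition~\ref{vanish}.

By Lemmas~\ref{wkb} and~\ref{center}, $\mu(\Delta_e)=\varphi(u_e)$ on every edge, and
\[
\alpha(\Delta)=\alpha\bigl(\exp\lambda J\bigr)+\sum_\Sigma\beta_\Sigma\mathbf 1_\Sigma
\]
with some $\beta_\Sigma\in\Rb/\Lambda$. We have no control over the $\beta_\Sigma$, but they drop out of \eqref{zero}, since \eqref{tele} is a rational linear relation and so holds for $\varphi(u)$ too. If the vector $w=\varphi(u)$ has integer entries, we obtain
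\begin{equation}\label{count}
\lim\exp\bigl(i\lambda\langle w,\im J\rangle\bigr)\in\exp(i\Lambda).
\end{equation}

Choose a real number $\vartheta_0\notin\Lambda$. For small $\epsilon$, the quantity $\lambda\langle w,\im J\rangle$ never belongs to $\vartheta_0+2\pi\Zb$ in the region described in the proposition. Otherwise we could form a sequence \eqref{seq} violating \eqref{count}. By continuity, its oscillation along any path in that region is at most $2\pi$.

Finally, expanding the numbers $u_e$ in a basis of their $\Qb$-span expresses $u$ as a finite real linear combination of integer vectors of the form $\varphi(u)$. Summing the corresponding bounds proves the proposition. \qed

\section{Application to quasiclassical blocks}\label{secapp}

\subsection{Proof of Theorem~\ref{A}}
The main point is the following statement.

\begin{prop}\label{bounded}
Every $b_*\in\mathcal B$ is the center of a coordinate ball $B$ such that $\bE$ is bounded on each connected component of $\Pi^{-1}(B)$.
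\end{prop}
\begin{proof}
Suppose not. Then for every $m$ there are $\lambda_m\ge m$ and a path $\ell_m$ in $\mathcal P$ with $|\Pi-b_*|<1/m$, along which $|\mathbf E|=|\bE|/\lambda_m^2$ goes from $1$ to $2$ and stays between these values.

\emph{Step 1: limit continua.} Call a \emph{limit continuum} any set with more than one point which is a Hausdorff limit, along a subsequence, of the images in $\mathbf E$-space of subarcs of the $\ell_m$. Such sets exist. We identify their points with nonzero differentials $q\,dz^2$ on the sphere with punctures $\bt_*$. If $K$ is a limit continuum and $q\in K$, then every neighborhood of $q$ contains a limit continuum $K'\subset K$ passing through $q$. To see this, follow the subarcs from points converging to $q$ until they first reach a small sphere around $q$.

\emph{Step 2: periods.} Choose a point of $K$ at which the number of distinct zeros away from the punctures is maximal. At nearby points of $K$, no zero splits and none leaves a puncture. So there is a limit continuum contained in a family $\mathcal S$ of the form
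\[
q=c_0\prod_i(z-z_i)^{k_i}\prod_{k=0}^{n-2}(z-t_k)^{n_k},
\]
where the exponents are fixed and $(c_0,z_1,z_2,\dots)$ ranges over an arbitrarily small ball. The compact Riemann surfaces $\hat X_q$ of $\sqrt q$ form a locally trivial family over $\mathcal S$, so we can identify their cohomology groups. Let $\mathbf p(q)\in H^1(\hat X,\Cb)$ be the class of $\sqrt q\,dz$, and denote the intersection product by a dot.

The derivative of $\mathbf p$ along a nonzero tangent vector $\dot q$ is the class of $\dot q\,dz/2\sqrt q$. At $z_i$, the order of $\dot q$ is at least $k_i-1$, and at each puncture it is at least that of $q$. The form is therefore square integrable, hence holomorphic on $\hat X_q$, and Riemann's bilinear relation gives $\re\dot{\mathbf p}\cdot\im\dot{\mathbf p}>0$. If the ball is small enough, it follows that
\begin{equation}\label{pos}
\re\bigl(\mathbf p(q)-\mathbf p(q')\bigr)\cdot\im\bigl(\mathbf p(q)-\mathbf p(q')\bigr)>0\qquad\text{for }q\ne q'\text{ in }\mathcal S.
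\end{equation}

\emph{Step 3: conserved periods.} Take any $q_*\in\mathcal S$ and construct $\mathsf T_*$ and $\mathcal H$ for it. For $q\in\mathcal S$ near $q_*$, let $p_e(q)$ be the integral of $\sqrt q\,dz$ along $e$, where the endpoints of the spokes follow the zeros. The difference $p-J$ vanishes on regular edges and is constant on each sector. By \eqref{tele}, $\mathcal H(q)=\langle a,b\rangle$ with $a=\re p(q_*)$ and $b=\im p(q)$.

The sides of each triangle can be numbered counterclockwise so that $p_{e_3}=p_{e_1}+p_{e_2}$. The triangle then contributes $-(a_{e_1}b_{e_2}-a_{e_2}b_{e_1})$ to $\langle a,b\rangle$. Each of its two lifts to $\hat X$ contributes $\frac12(a_{e_1}b_{e_2}-a_{e_2}b_{e_1})$ to the intersection product, as one sees by using forms which are constant on every triangle. Hence
\[
\mathcal H(q)=-\re\mathbf p(q_*)\cdot\im\mathbf p(q).
\]
By Proposition~\ref{cons}, this function of $q$ is constant on every limit continuum in $\mathcal S$ which lies close enough to $q_*$.

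\emph{Step 4: contradiction.} For a limit continuum $K\subset\mathcal S$, let $D(K)$ be the real span of the vectors $\im(\mathbf p(q)-\mathbf p(q'))$ with $q,q'\in K$. Choose $K$ with $\dim D(K)$ minimal. Given $q_*\in K$, Step~1 provides an arbitrarily small limit continuum $K'\subset K$ through $q_*$. Minimality gives $D(K')=D(K)$, and Step~3 gives $\re\mathbf p(q_*)\cdot D(K')=0$. Thus $\re\mathbf p(q_*)\cdot D(K)=0$ for all $q_*\in K$. Applied to two distinct points of $K$, this contradicts \eqref{pos}.
\end{proof}

Let $U$ be a component of $\Pi^{-1}(B)$. It is closed in $\Pi^{-1}(B)$ and $\bE$ is bounded on it, so $\Pi:U\to B$ is proper. Its fibers are compact analytic subsets of $\Cb^d$ and are therefore finite. A finite holomorphic map between connected manifolds of equal dimension is a surjective branched covering. Every holomorphic function on $U$ is then a root of a monic polynomial with coefficients holomorphic on $B$.

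In the situation of (ii), the solution eventually stays in one such component over a ball centered at $\ell(1)$. Its set of limit points is nonempty, connected and contained in a finite fiber, so it is a single point. This proves (ii).

The number of points of a fiber, counted with multiplicity, is a locally constant function on $\mathcal B$ with values in $\mathbb N\cup\{\infty\}$. It is thus constant. The solutions \eqref{branch} show that it exceeds any given number somewhere, so it is infinite. This proves (i) and the statement about the number of components. \qed

\subsection{Proof of Theorem~\ref{B}}
The set $\mathcal Y$ is defined by $d$ equations in a manifold of dimension $2d$, and its fibers over $\mathcal T$ are discrete. It therefore has pure dimension $d$. Let $Y$ be an irreducible component. By Theorem~\ref{A}, over a small ball in $\mathcal T$ every connected component of $Y$ is finite, and so maps onto the ball. Consequently, over any connected open set $O\subset\mathcal T$, every connected component of $Y$ has open and closed image in $O$, and maps onto $O$.

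Taking $O=\mathcal T$ proves surjectivity. Now take $O=\mathcal T_\epsilon$ and a connected component of $Y$ over it. By Lemma~\ref{barrier}, $N$ is bounded on this component. It thus contains a sequence of points with $\boldsymbol\tau\to0$ along which $\boldsymbol\omega^2$ converges. The limit satisfies $\cos2\pi\omega_j=\cos2\pi\sigma_j$, that is, $\omega_j^2=(\sigma_j+m_j)^2$ for some $\mathbf m\in\Zb^d$. By uniqueness in the implicit function theorem, the sequence eventually lies on the branch \eqref{branch}. Since $\mathcal Y$ is smooth along this branch, $Y$ contains it.

The points where $Y$ is singular or ramified over $\mathcal T$ form a proper analytic subset. Its complement in $Y$ is connected and dense, which gives the last assertion. \qed

\subsection{Heun equation}\label{secheun}
For $n=4$, the space $\mathcal T$ is the upper half-plane. By Theorem~\ref{A}, the expansion of the accessory parameter in the elliptic nome either converges in the whole unit disc, or has an algebraic branch point on its circle of convergence.

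The second alternative occurs. Write $t=t_2$ and $\mathcal E=(x+\frac12)^2+\theta_t^2-\theta_\infty^2-\frac14$. The trace of the monodromy around $0$ and $1$ is holomorphic in $(x,1/t)$ near the origin. The first order correction to $\sigma$, recalled in \cite[Subsection~2.4]{LN}, gives
\[
\frac{\cos^2\pi\sigma}{\pi^2}=x^2-\frac At+O\bigl(|x|^4+|x/t|+|t|^{-2}\bigr),\qquad A=(\theta_0^2-\theta_1^2)(\theta_\infty^2-\theta_t^2).
\]
Suppose that $A\ne0$ and that $\sigma\ne\frac12$ is close to $\frac12$. By the Weierstrass preparation theorem, the branches $\mathcal W_\sigma$ and $\mathcal W_{\sigma-1}$ meet at a square root branch point with $1/t\sim-(\sigma-\frac12)^2/A$. As $\sigma\to\frac12$, this point approaches the center of the expansion, which accounts for the poles of its coefficients.

\subsection{Higher genus}
Let $\mathcal T$ now be the Teichm\"uller space of surfaces of genus $g$ with $n$ punctures, where $d=3g-3+n>0$. Fix a pants decomposition and a spin structure, so that the monodromy takes values in $\mathrm{SL}_2(\Cb)$. Let $\mathcal P$ be the space of triples consisting of a point of $\mathcal T$, exponents $\bth$, and a projective connection $T$ with leading coefficients $\delta_k$ at the punctures. It is an affine bundle of rank $d$ over $\mathcal T\times\Cb^n$. Define $\mathcal B$ and $\Pi$ as before.

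\begin{thm}\label{C}
Theorem~\ref{A} holds in any genus. If $2\sigma_j\notin\Zb$ for all $j$, then every irreducible component of the set of solutions of \eqref{mon} projects onto $\mathcal T$ and contains one of the perturbative branches.
\end{thm}
\begin{proof}
Genus zero was used in four places.

(1) \emph{Coordinates.} Locally on $\mathcal T$, write $T=T_0+\sum_k\mathcal E_kq_k$, where $T_0$ is a holomorphic reference connection and the $q_k$ are a holomorphic basis of quadratic differentials with at most simple poles at the punctures. A smooth trivialization of the family of surfaces carries the vertices and edges of $\mathsf T_*$ to the nearby fibers. The estimates of Section~\ref{secwkb} are local, and they apply unchanged in holomorphic charts of the family.

(2) \emph{Genericity in Proposition~\ref{vanish}.} We used that $\Gamma$ is torsion-free, that its representation variety is irreducible, and that in some representation non-commuting elements have no common eigenvector. For $n>0$ the group is still free. For $n=0$, the variety $\operatorname{Hom}(\Gamma,\mathrm{SL}_2(\Cb))$ is irreducible by \cite{RBC}, and a lift of a Fuchsian representation has the required property.

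(3) \emph{The family $\mathcal S$.} Near a given differential, those whose zeros neither split nor leave the punctures form an analytic set. A limit continuum in an analytic set either lies in its singular locus or passes through a smooth point. By Step~1 and induction on the dimension, there is a limit continuum in a complex submanifold of this set, which we take as $\mathcal S$. The zeros move holomorphically along it, so Steps~2--4 apply. The surface $\hat X$ may be disconnected, which changes nothing.

(4) \emph{The differentials $\phi_e$.} Plumbing along a trivalent graph produces surfaces with a projective structure, relative to which $T$ is a quadratic differential. Consider quadratic differentials with at most double poles at the punctures and nodes, and with matching leading coefficients at each node. They form a space of dimension $d+n$ on every fiber, including the nodal ones, and hence a vector bundle over the polydisc. The leading coefficients at the punctures and the constant Laurent coefficients on the necks are holomorphic functionals on this bundle. They are independent at $\boldsymbol\tau=0$. Let the $\phi_e$ be the dual frame. Near a node they have the form $f(x,x',\boldsymbol\tau)\,dx^2/x^2$ with $f$ holomorphic, so \eqref{phi} holds. The rest of Section~\ref{secpert} then applies. The spin structure may change the sign of a trace, which amounts to shifting $\sigma_j$ by $\frac12$.
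\end{proof}

\section{Discussion and outlook}

Taken together, the series $\mathcal W_{\bs+\mathbf m}$ continue to an infinitely sheeted branched cover of Teichm\"uller space, which consists of all Fuchsian equations with the prescribed traces. In particular, an analytic relation among accessory parameters and monodromy data which holds on all perturbative branches propagates to all these equations. This gives a precise meaning to the use of expressions such as the Trieste formula outside their domain of convergence.

We have worked throughout with the monodromy definition of $\mathcal W$ and have not addressed its identification with the limit of Virasoro blocks. It would be valuable to know which sheet governs that limit at a given point far from the degeneration. We have also not determined which shifts $\mathbf m$ belong to the same irreducible component, or how the branch points are distributed.

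Finally, confluent equations with several accessory parameters lie outside the present argument. There the limiting differential has poles of higher order, and Lemma~\ref{wkb}(b) fails. An analog of Proposition~\ref{vanish} involving Stokes data might allow one to connect their weak and strong coupling expansions.

\end{document}
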